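# Beyond one and a half dimensions: a quasi-polynomial reduction from revenue to welfare for many bidders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study revenue maximization for any number of bidders under any downward-closed feasibility constraint. Each bidder's type consists of many independent components, with arbitrary correlation inside each one. A component may be a single item, a FedEx package with a value and a deadline, or a whole explicitly listed type. The number of types can be exponential in the input length $N$. We show the following for every fixed $\varepsilon>0$:

- **Revenue reduces to welfare in quasi-polynomial time.** Given an oracle for welfare maximization, an exactly Bayesian incentive compatible auction earns a $1-\varepsilon$ fraction of the optimal revenue and runs in time $\exp(\operatorname{polylog}N)$.
- **Near-optimal prices have short descriptions.** For one bidder, a convex price function specified by $\exp(\operatorname{polylog}N)$ bits suffices, however complicated the constraint is.

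The main tools are an approximation of utility functions at sparse anchor types and a small sample of types that retains the concentration of a product distribution.

## 1 Introduction

Optimal multi-dimensional auctions are hard to describe and hard to find. Even for one buyer they can require infinite menus [DDT17], and computing them is #P-hard [DDT14]. One response is to use simple mechanisms and accept a constant fraction of the optimal revenue [BILW14, Yao15, CZ17]. Another is to insist on a $1-\varepsilon$ fraction and ask how much complexity this takes.

Saxena, Schvartzman and Weinberg [SSW18] took the second route for one bidder in the FedEx problem [FGKK16]. They showed that exact optimality can require exponentially many menu options, while polynomially many suffice for a $1-\varepsilon$ fraction. They left two directions open: types with many dimensions, and more than one bidder.

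The general tool for such settings is the reduction from revenue to welfare of Cai, Daskalakis and Weinberg [CDW12]. Its running time is polynomial in the number of types, and hence exponential in the number of independent items. Kothari, Mohan, Schvartzman, Singla and Weinberg [KMSSW19] avoided this cost for one unit-demand buyer. They asked whether subexponential time is possible for an additive buyer, or for several buyers. We give a quasi-polynomial reduction that covers both cases and every downward-closed constraint.

### 1.1 Bidders with many independent components

The seller chooses a set of *elements* from a downward-closed family. Each element belongs to one bidder, who is additive over the elements she receives. Her elements are grouped into *components*. The value vectors of different components are independent, and each has an arbitrary, explicitly listed distribution. The model includes:

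- **Independent items.** Each bidder–item pair is a component. Demand constraints, such as unit demand or matroids, are folded into the feasible family. This loses nothing: giving a bidder only the subset she uses preserves her value and can only lower the value of a misreport.
- **Explicit correlated types.** Each bidder has one component, as in [CDW12].
- **FedEx with many bidders and packages.** A component is a package, and its elements are the shipping days. Its value and deadline may be correlated, and each day has a capacity.

### 1.2 Our results

Let $\mathsf{OPT}$ be the largest revenue of a Bayesian incentive compatible (BIC) and interim individually rational (IR) mechanism. A *welfare oracle* returns a maximum-weight feasible set for given weights.

**Theorem 1.1.** *For every $\varepsilon>0$ and every instance of length $N$, there is a randomized mechanism that is exactly BIC and IR, never pays the bidders, and has expected revenue at least $(1-\varepsilon)\mathsf{OPT}$. Given a welfare oracle, it can be constructed and run in expected time*
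$$\exp\!\Big(\big(\tfrac{\log N}{\varepsilon}\big)^{O(1/\varepsilon^2)}\Big).$$

The oracle runs in polynomial time for additive, unit-demand and matroid-constrained bidders, by matroid intersection. It also does so for FedEx with many packages, by bipartite matching. No assumption is made on the tails of the distributions.

**Theorem 1.2.** *For one bidder, a $1-\varepsilon$ fraction of $\mathsf{OPT}$ is obtained by posting a convex price function on the feasible lotteries, with ties broken in the seller's favor. Its description length, and the time to find a best response using the oracle, obey the bound of Theorem 1.1.*

### 1.3 Our techniques

The polygon approximations of [SSW18] record a one-dimensional curve at a few anchor points. We record a bidder's utility function at *sparse types*, which specify polylogarithmically many components.

To see why this can suffice, split a type's value for its allocation into a few large contributions and many small ones. If a noticeable fraction of types can obtain some total from small contributions, then concentration of measure lets almost every type obtain nearly that total. So the small contributions can be charged for by a fixed fee, and incentives depend only on the large ones.

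Which contributions are large depends on the mechanism, and the natural program over anchor values is not convex. Solving a linear program on independent samples does not work either, since it can tailor each allocation to one sample. We instead build a sample that is a union of product spaces in many overlapping ways. Whatever solution the program returns, concentration applies to it in most of these product spaces.

Finally, bidders compete for elements. A second linear program prices this competition, and a VCG auction among simulated bidders makes the result exactly truthful.

### 1.4 Related work

**Menu complexity.** Menu size was introduced by Hart and Nisan [HN19]. Their examples also show that simple mechanisms guarantee no constant fraction of the revenue once values inside a component may be correlated. Babaioff, Gonczarowski and Nisan [BGN17] bounded the menu size for an additive buyer with independent items by an exponential, and asked about richer description languages. Theorem 1.2 addresses that question. Our treatment of very large values builds on [BGN17, KMSSW19].

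**Approximation schemes.** Earlier schemes assume symmetry [DW12], monotone hazard rates [CH13], or a single buyer who is unit-demand or has restricted marginals [KMSSW19]. For independent items, constant factors are computable in polynomial time even for XOS bidders [COZ22]. We know of no published subexponential scheme for one additive buyer with arbitrary independent values.

**Borrowed tools.** Estimating feasibility from sampled profiles comes from [CDW12]. Replicas and discounted prices come from reductions to BIC mechanisms [HKM11, DW12]. Extracting concentrated value by an entry fee follows [BILW14, Yao15], and the random reserve in Lemma 2.1 follows [BBM08]. Our sample is in the spirit of Nisan–Wigderson designs [NW94].

### 1.5 Organization

Section 2 fixes notation. Section 3 constructs the sample and solves a linear program on it. Section 4 turns the solution into price functions. Section 5 implements them and proves both theorems. The remaining proofs are in the appendices.

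## 2 Preliminaries

There are $n$ bidders and $d$ elements, and bidder $i$ owns the set $E_i$. We write $v^j\ge0$ for the value vector of component $j$, and pad vectors with zeros when needed. We may assume that every singleton is feasible. Let $P$ be the convex hull of the feasible sets and $h(\varphi)=\max_{y\in P}\varphi\cdot y$.

A mechanism with interim allocations $x_i$ and payments $p_i$ is BIC and IR if
$$v\cdot x_i(v)-p_i(v)\ge\max\{0,\ v\cdot x_i(v')-p_i(v')\}\qquad\text{for all types }v,v'.$$
An optimal mechanism has $p_i\ge0$, since otherwise all of bidder $i$'s payments could be raised.

We take $N$ to be at least the input length, $1/\varepsilon$, and a large constant. It suffices to prove a $1-O(\varepsilon)$ guarantee for small rational $\varepsilon$. Set
$$T=N^5,\quad W=N^6,\quad \zeta=N^{-3},\quad \theta_k=N^{-2k-20},\quad J=\lceil\varepsilon^{-2}\rceil,$$
$$\delta=\frac{\varepsilon^2}{J\lceil\ln N\rceil},\quad \kappa=\lceil360\,\delta^{-3}\ln N\rceil,\quad k_a=\kappa^{a+1}\ \ (0\le a\le 2J),\quad k^*=k_{2J}.$$

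### 2.1 Core and tail

Unless all values are zero, scale them so that $\max_t t\cdot\Pr[\|v\|_\infty\ge t]=1$, where $v$ is the whole profile. Offering a single element at the best price shows that $\mathsf{OPT}\ge1$.

A type is *core* if all its values are at most $T$, and *tail* otherwise. Bidder $i$ is tail with probability $\alpha_i\le1/T$. Conditioned on being core, her components remain independent, and she values every allocation at most $W$.

The *leading* component of a type or profile is the one with the largest $\|v^j\|_\infty$, with ties broken by index. The *tail vector* $\tau$ of a tail type keeps its leading component and zeroes the others. There are at most $N$ tail vectors, and $q_\tau>0$ denotes the probability of $\tau$. Let $v^\circ$ be the profile with tail bidders zeroed, and put $\mu=\mathbb E\,h(v^\circ)$.

**Lemma 2.1.** *(a) The expected sum of $\|v^j\|_1$ over the non-leading components of the profile, counted only when some bidder is tail, is at most $N^{-3}$. (b) $\mu\le7\ln N\cdot\mathsf{OPT}$.*

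### 2.2 Populations

A *population* gives each bidder a finite distribution over *points*, each carrying a core type. In a random profile, bidder $i$ is independently absent with probability $\alpha_i$ and otherwise draws a point. For a function $g$ on points, write
$$\langle g\rangle=\sum_i(1-\alpha_i)\,\mathbb E[g(\text{point of bidder } i)].$$

A *plan* $x$ assigns a vector in $[0,1]^{E_i}$ to each point of bidder $i$. A *rule* $y$ maps profiles to $P$, and $z^y$ is its interim allocation. Given a bid vector $\varphi$ at each point, let $H(\varphi)$ be the expectation of $h$ on a random profile of bids, where absent bidders bid zero. The *deficit* of a plan is
$$\operatorname{Def}(x)=\min_y\big\langle\|(x-z^y)_+\|_1\big\rangle=\max_{0\le\varphi\le1}\big(\langle\varphi\cdot x\rangle-H(\varphi)\big).$$
The equality is the minimax theorem. By homogeneity,
$$\langle\varphi\cdot x\rangle\le H(\varphi)+c\operatorname{Def}(x)\qquad\text{whenever }0\le\varphi\le c.\tag{1}$$

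The function $h$ is $d$-Lipschitz in the supremum norm. By Hoeffding's inequality and a net, an average over sampled profiles estimates $H$ uniformly on $0\le\varphi\le W$ with probability $1-1/N$. The number of samples is polynomial in $N$, the number of points, and the inverse accuracy.

All our optimization problems are linear programs built from $P$ and explicit constraints by products, intersections, convex hulls, projections and duality. The equivalence of optimization and separation [GLS88] solves them exactly with polynomial overhead. It also writes any point of $P$ as a lottery over feasible sets.

## 3 A Sample That Behaves Like a Product Distribution

We first make precise the claim that small contributions are available to everyone.

**Definition 3.1.** The *contribution* of component $j$ to $v\cdot x$ is $v^j\cdot x^j$. Let $\operatorname{rest}_k(v,x)$ be the sum of all but the $k$ largest contributions; it is concave in $x$. Let $c_j$ be contribution $j$ capped at the $k$-th largest contribution, or at zero if there are fewer than $k$ components. Given a partition of the components into buckets, $(v,x)$ is *$k$-spread* if
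$$\sum_{\text{buckets }\beta}\Big(\sum_{j\in\beta}c_j\Big)^2\le\frac{2}{\delta k}\Big(\sum_jc_j\Big)^2.$$

We always have $\sum c_j^2\le(\sum c_j)^2/k$. So every pair is $k$-spread for singleton buckets.

**Lemma 3.2.** *Let $\omega$ range over a finite product probability space with one coordinate per bucket, which determines the values of $v(\omega)$ in that bucket. Let $k=\kappa l$ with $l\ge1$. Suppose each $\omega\in A$ has an allocation $x_\omega$ such that $(v(\omega),x_\omega)$ is $k$-spread, and that*
$$\operatorname{rest}_l(v(\omega'),x_\omega)<(1-\delta)\operatorname{rest}_k(v(\omega),x_\omega)\qquad\text{for all }\omega\in A,\ \omega'\in Z.$$
*Then $\Pr[A]\Pr[Z]\le\theta_l^2/2$.*

### 3.1 The sample

Choose a prime $B$ between $k^*\lceil\log_2N\rceil$ and twice that number. Give each component $j$ a distinct polynomial $\chi_j$ over $\mathbb F_B$ of degree less than $\lceil\log_2N\rceil$. Each $\rho\in\mathbb F_B$ defines a partition, which puts $j$ in bucket $\chi_j(\rho)$. Two components share a bucket for at most a $1/k^*$ fraction of the $\rho$.

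Write the core distribution of component $j$ as the image of a uniform element of a finite cyclic group under a map $\operatorname{val}_j$. For an integer $m$ chosen below, draw independent uniform group elements $\xi_j(\rho,t)$ for $\rho\in\mathbb F_B$ and $t\in[m]$. In the population $\Omega$, each bidder's points are uniform on $[m]^{\mathbb F_B\times\mathbb F_B}$ and carry the types
$$v^j(\omega)=\operatorname{val}_j\Big(\sum_{\rho\in\mathbb F_B}\xi_j\big(\rho,\ \omega(\rho,\chi_j(\rho))\big)\Big).$$

A *$\rho$-slice* fixes all coordinates $\omega(\rho',\cdot)$ with $\rho'\ne\rho$. It is a product space $[m]^B$ with one coordinate for each bucket of partition $\rho$.

**Lemma 3.3.** *Fix $\exp(N^{O(k^*)})$ functions from profiles of core types to $[0,1]$, called tests. For a suitable $m=N^{O(k^*)}$, the following holds with probability $1-1/N$. For every test and every choice of one slice per bidder, the average over the product of the slices is within $\theta_{k^*}/2$ of the expectation under the core distributions.*

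Our tests are listed in Appendices B and C. They do not depend on $m$ or on the sample.

### 3.2 The first linear program

Each point $\omega$ has variables $x(\omega)\in[0,1]^{E_i}$ and $p(\omega)\ge0$. Write $u(\omega)=v(\omega)\cdot x(\omega)-p(\omega)$. Each tail vector $\tau$ has variables $u_\tau$, $p_\tau\ge0$, and $y_\tau\in P$ supported on its component. A bidder's *entries* are her pairs $(x(\omega),p(\omega))$ and $(y_\tau,p_\tau)$, together with $(0,0)$.

Let $\widehat H$ estimate $H_\Omega$ to within $N^{-11}$. Maximize $\langle p\rangle_\Omega+\sum_\tau q_\tau p_\tau$ subject to
$$u(\omega)\ge v(\omega)\cdot x'-p',\qquad u_\tau\ge\tau\cdot x'-p'\qquad\text{for all entries $(x',p')$ of the same bidder},\tag{2}$$
$$\sum_\tau q_\tau(u_\tau-\tau\cdot y_\tau+p_\tau)\le N^{-3},\tag{3}$$
$$\langle\varphi\cdot x\rangle_\Omega\le\widehat H(\varphi)+N^{-10}\qquad\text{for all }0\le\varphi\le1.\tag{4}$$

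After solving the program, draw $R=N^{23}$ independent uniform slices for each bidder, and label them by $s\in[R]$. These form a population $\Sigma$, whose points consist of a uniform label and a uniform point of that slice. A point of $\Sigma$ is *clean* if $(v(\omega),x(\omega))$ is $k_a$-spread for its slice's partition for every $a$.

**Proposition 3.4.** *With probability $1-O(1/N)$:*

1. $\langle p\rangle_\Sigma+\sum_\tau q_\tau p_\tau\ge\mathsf{OPT}-O(N^{-2})$.
2. $\operatorname{Def}_\Sigma(x)\le N^{-8}$.
3. $\langle v\cdot x\rangle_\Sigma\le\mu+1$ *and* $\langle (v\cdot x)\mathbf 1_{\rm unclean}\rangle_\Sigma\le(2J+1)\delta(\mu+1)+N^{-2}$.

## 4 From the Sample to Price Functions

We now compress the solution on each chosen slice into a price function for all types. Its main options are *vouchers*. A voucher lets the bidder choose any allocation in a polytope, for a fixed fee plus the cost she imposes on the others.

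Choose $a\in\{0,\dots,J-1\}$ to minimize $\langle(\operatorname{rest}_{k_{2a}}-\operatorname{rest}_{k_{2a+2}})\mathbf 1_{\rm clean}\rangle_\Sigma$, evaluated at $(v(\omega),x(\omega))$. Put $K=k_{2a}$, $K'=\kappa K$ and $K''=\kappa K'$. The sum over $a$ telescopes, so
$$\langle(\operatorname{rest}_K-\operatorname{rest}_{K''})\mathbf 1_{\rm clean}\rangle_\Sigma\le\varepsilon^2\langle\operatorname{rest}_\kappa\mathbf 1_{\rm clean}\rangle_\Sigma.\tag{5}$$

For a function $g$ on a slice, let $\operatorname{quant}_\theta(g)$ be the least multiple $t$ of $\zeta$ with $\Pr[g>t]<\theta$. Then $\Pr[g>t-\zeta]\ge\theta$.

**Step 1: anchors and vouchers.** Fix a chosen slice of bidder $i$. An *anchor* is one of her tail vectors, or a core type with all but at most $K'$ components zeroed. There are at most $N^{2K'}$ anchors. At clean points define
$$g_w(\omega)=w\cdot x(\omega)+(1-\delta)\operatorname{rest}_{K''}-p(\omega),\qquad g_*(\omega)=(1-\delta)\operatorname{rest}_\kappa-p(\omega),$$
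and set both to zero at unclean points. Put
$$U(w)=\operatorname{quant}_{\theta_{K'}}(g_w),\qquad b=\max\{0,\operatorname{quant}_{\theta_1}(g_*)\}.$$

A point is *kept* if it is clean and $g_w(\omega)\le U(w)$ for every anchor $w$. Its *class* is $c=(w,\ell)$. Here $w$ is $v(\omega)$ restricted to the $K$ largest contributions, and $\ell$ is $g_w(\omega)$ rounded down to a multiple of $\zeta$. There are at most $N^{2K+10}$ classes. For each class that occurs, define
$$Q_c=\{x\in[0,1]^{E_i}:\ (w'-w)\cdot x\le U(w')-\ell\ \text{ for every anchor }w'\}.$$
A kept point's allocation lies in its own $Q_c$, because $(w'-w)\cdot x(\omega)=g_{w'}(\omega)-g_w(\omega)$.

**Step 2: the cost of competition.** Consider the zero-sum game with payoff
$$\langle(v-\varphi)\cdot\hat x\rangle_\Sigma+H_\Sigma(\varphi).$$
The maximizer chooses $\hat x(\omega)\in Q_{c(\omega)}$ at kept points and zero elsewhere. The minimizer chooses $0\le\varphi\le W$. Replace $H_\Sigma$ by an estimate of accuracy $\zeta/(4Rm^B)$ and compute a saddle point $(\hat x,\varphi)$.

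Let $S_i(\psi)=\mathbb E\,h(\psi+\varphi_{-i})$, where $\varphi_{-i}$ is a random profile of the other bidders' bids. Average over $N^{O(1)}$ sampled profiles, rounded to multiples of $\zeta/(2d)$, to get $\widehat S_i$. With probability $1-1/N$, every $\widehat S_i$ is within $\zeta$ of $S_i$ on $[0,W]^{E_i}$. Define
$$C_i(x)=\max_{\psi\in[0,W]^{E_i}}\big(\psi\cdot x-\widehat S_i(\psi)+\widehat S_i(0)\big).$$

**Step 3: fees.** For each class $c=(w,\ell)$ of the slice, put
$$F_c(v)=\max_{x\in Q_c}\big(w\cdot x+(1-\delta)\operatorname{rest}_{K'}(v,x)-C_i(x)\big),\qquad f_c=\operatorname{quant}_{\theta_K}(F_c).$$
The slice has three kinds of options:

- any $x\in Q_c$, at price $C_i(x)+f_c-\ell$;
- each entry $(y_\tau,p_\tau)$, with $y_\tau$ rounded down to multiples of $\zeta/(dv_{\max})$ and $p_\tau$ rounded down to a multiple of $\zeta$, where $v_{\max}$ is the largest value;
- the empty allocation, at price $-b$.

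For the slice with label $s$, let $\pi_i^s(x)$ be the least expected price of a mixture of options whose mean allocation dominates $x\ge0$. It is infinite if there is no such mixture. This function is convex and nondecreasing, and $\pi_i^s(0)\le-b\le0$. We usually drop its indices.

The *price list* consists of $K$ and all the anchor values, classes, fees, numbers $b$, rounded tail entries and rounded bids. It takes $N^{O(k^*)}$ bits, **independently of $m$**. This is why guarantees on the sample will extend to the true distribution.

Let $D$ be the population whose points are pairs $(s,v)$ of a uniform label and a true core type. Define
$$\tilde u(s,v)=\max_x\big((1-\delta)v\cdot x-\pi_i^s(x)\big),\qquad V=\max_{y,\ x\le z^y}\big\langle v\cdot x-(1-\varepsilon)\pi(x)\big\rangle_D.$$

**Proposition 4.1.** *With probability $1-O(1/N)$:*

1. $\langle\tilde u\rangle_D\le\langle u\rangle_\Sigma+O(N^{-2})$.
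2. $\tau\cdot x-\pi(x)\le u_\tau+N^2$ *for every tail vector, label and allocation.*
3. $V\ge\langle u+\varepsilon p\rangle_\Sigma-2\varepsilon^2\langle p+b\rangle_\Sigma-O(\varepsilon^2)\mathsf{OPT}$.

The first two parts say that the prices leave bidders little more utility than the linear program did. The third says that a feasible plan delivers nearly that utility while collecting nearly the planned revenue.

## 5 From Price Functions to a Truthful Auction

Choose a prime $M$ between $N^{16}$ and $2N^{16}$. Each bidder has $M$ *replicas*, indexed by $\mathbb F_M$. There are $M^2$ *rows* $r=(r_1,r_2)\in\mathbb F_M^2$, and row $r$ contains replica $r_1+ir_2$ of bidder $i$. Each replica lies in $M$ rows, and replicas of different bidders share exactly one row. The auction proceeds as follows.

1. Choose a uniform *real row* and place the reports in it. Draw every other replica's type from its prior. Give every replica an independent uniform label.
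2. Choose $y_r\in P$ for all rows and $0\le x_{ik}\le z_{ik}$ for all replicas, where $z_{ik}$ is the average of $y_r|_{E_i}$ over the rows containing replica $(i,k)$. Maximize
$$\sum_{i,k}\big(v_{ik}\cdot x_{ik}-(1-\varepsilon)\pi(x_{ik})\big),\tag{6}$$
using a deterministic solver that is not told the real row.
3. Draw a feasible set with marginals $y_r$ for the real row. If bidder $i$ is replica $k$, keep each of her elements $e$ with probability $x_{ik,e}/z_{ik,e}$.
4. Charge her $(1-\varepsilon)(\pi(x_{ik})-\pi(0))$ plus her externality. The externality is the maximum of the other replicas' terms in (6), minus their value in the chosen solution.

Let $\mathsf{Obj}$ be the expected optimum of (6) divided by $M$, and let $\Pi=\frac1M\mathbb E\sum_{i,k}\pi(x_{ik})$. Both assume truthful reports and a fixed price list.

**Proposition 5.1.** *For every price list, the auction is BIC and IR and has nonnegative payments. Its revenue is at least $(1-\varepsilon)(\Pi+\langle b\rangle_\Sigma)$. Moreover,*
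$$\mathsf{Obj}\ge V+\sum_\tau q_\tau\big(\tau\cdot y_\tau-(1-\varepsilon)p_\tau\big)-O(N^{-2}).$$

**Proof of Theorem 1.1.** The construction of the price list does not use the reports, so Proposition 5.1 gives the incentive claims. Now condition on Propositions 3.4 and 4.1. They hold with probability $1-O(\varepsilon)$, and revenue is nonnegative otherwise.

A core replica contributes at most $\tilde u+\delta\,v\cdot x+\varepsilon\pi(x)$ to (6). By feasibility in each row, the terms $\delta\,v\cdot x$ contribute at most $\delta\mu$ to $\mathsf{Obj}$. A tail replica contributes at most $u_\tau+N^2+\|v-\tau\|_1+\varepsilon\pi(x)$. Since $\sum q_\tau\le N/T$, Lemma 2.1 and Proposition 4.1(1) give
$$\mathsf{Obj}\le\langle u\rangle_\Sigma+\sum_\tau q_\tau u_\tau+\varepsilon\Pi+O(\varepsilon^2)\mathsf{OPT}.$$
In the other direction, Proposition 5.1, Proposition 4.1(3) and (3) give
$$\mathsf{Obj}\ge\langle u+\varepsilon p\rangle_\Sigma+\sum_\tau q_\tau(u_\tau+\varepsilon p_\tau)-2\varepsilon^2\langle p+b\rangle_\Sigma-O(\varepsilon^2)\mathsf{OPT}.$$
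The utilities cancel. Dividing by $\varepsilon$ and applying Proposition 3.4(1),
$$\Pi+\langle b\rangle_\Sigma\ge(1-2\varepsilon)\langle p+b\rangle_\Sigma+\sum_\tau q_\tau p_\tau-O(\varepsilon)\mathsf{OPT}\ge(1-O(\varepsilon))\mathsf{OPT}.$$

Every step takes time polynomial in $N$ and $m^{B^2}$. Both $B$ and $\log m$ are $(\log N/\varepsilon)^{O(1/\varepsilon^2)}$. The time bound is in expectation only because rational probabilities are sampled exactly. ∎

**Proof of Theorem 1.2.** With one bidder, each row contains one replica. So (6) separates and all externalities vanish. The bidder simply chooses her favorite $x\in P$ at price $(1-\varepsilon)(\pi^s(x)-\pi^s(0))$. Some price list and label earn at least the average revenue. ∎

## 6 Conclusions and Future Work

For products of explicitly listed components, near-optimal revenue reduces to welfare maximization with quasi-polynomial overhead. The number of bidders, the downward-closed constraint, and the correlation inside components are unrestricted.

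We do not obtain polynomial time, and whether it is possible in this generality remains open here. The logarithmic factors arise from union bounds over anchors and from the number of partitions in the sample. Our auction is Bayesian rather than dominant-strategy incentive compatible. The proof also uses linearity of values in an essential way, and for XOS valuations with large attribute spaces there are exponential communication lower bounds [RZ21].

## Appendix A. Omitted proofs of Section 2

**Proof of Lemma 2.1.** (a) Suppose some bidder is tail and component $j$ is not leading. Then another component has supremum norm at least $\max\{\|v^j\|_\infty,T\}$. Given $v^j$, this has probability at most $1/\max\{\|v^j\|_\infty,T\}$. If $j$ has $d_j$ elements, it therefore contributes at most
$$\frac{d_j}{T}\,\mathbb E\min\{\|v^j\|_\infty,T\}\le\frac{d_j(1+\ln T)}{T}.$$
Summing over $j$ gives at most $N^{-3}$.

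(b) VCG with reserve $t$ per element chooses $y(t)\in P$ maximizing $(v-t\mathbf 1)\cdot y$, and earns at least $t\|y(t)\|_1$. The convex function $t\mapsto h(v-t\mathbf 1)$ has derivative $-\|y(t)\|_1$ almost everywhere. Draw $t\in[1/d,T]$ with density $1/(t\ln(dT))$. On a profile with no tail bidder, the expected revenue is at least
$$\frac{h(v-\mathbf 1/d)-h(v-T\mathbf 1)}{\ln(dT)}\ge\frac{h(v)-1}{\ln(dT)}.$$
By (a), the other profiles contribute at most $N^{-3}$ to $\mu$. So $\mu\le2+6\ln N\cdot\mathsf{OPT}$. ∎

## Appendix B. Omitted proofs of Section 3

**Proof of Lemma 3.2.** We use Talagrand's inequality [Tal95]. In a product space, define
$$\operatorname{dist}(\omega,Z)=\sup_{a\ge0,\ \|a\|_2=1}\ \min_{\omega'\in Z}\sum_{\beta:\ \omega_\beta\ne\omega'_\beta}a_\beta.$$
Then $\Pr[Z]\Pr[\operatorname{dist}(\omega,Z)\ge t]\le e^{-t^2/4}$.

Assume $Z$ is nonempty and fix $\omega\in A$. Let $\eta$ be the cap in Definition 3.1, and put $L=\sum_jc_j=\operatorname{rest}_k(v(\omega),x_\omega)+k\eta$. The hypothesis forces $L>0$. Give each bucket the sum of its $c_j$ as its weight.

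Suppose $\omega'$ differs from $\omega$ in buckets of total weight at most $\delta L$. Then its contributions under $x_\omega$, capped at $\eta$, sum to at least $(1-\delta)L$. Since $l\le(1-\delta)k$,
$$\operatorname{rest}_l(v(\omega'),x_\omega)\ge(1-\delta)L-l\eta\ge(1-\delta)\operatorname{rest}_k(v(\omega),x_\omega).$$
So $\omega'\notin Z$. The weight vector has norm at most $L\sqrt{2/(\delta k)}$, which gives $\operatorname{dist}(\omega,Z)^2\ge\delta^3k/2$. Hence
$$\Pr[A]\Pr[Z]\le e^{-\delta^3k/8}\le N^{-45l}\le\theta_l^2/2.\qquad∎$$

**Proof of Lemma 3.3.** Fix a test and one slice per bidder. For a bidder with a $\rho$-slice, condition on all her $\xi_j(\rho',\cdot)$ with $\rho'\ne\rho$. Each point of her slice still has exactly her core distribution.

Group the remaining variables by bidder, bucket and $t\in[m]$. This gives $nBm$ independent groups, each of which changes the average by at most $1/m$. By the bounded differences inequality, a deviation of $\eta$ has probability at most $2\exp(-2\eta^2m/(nB))$.

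Take $\eta=\theta_{k^*}/2$, and take a union bound over the tests and the at most $(Bm^{B^2})^n$ choices of slices. A suitable $m=N^{O(k^*)}$ suffices. ∎

Below, a test whose range has length at most $N^8$ is shifted and rescaled into $[0,1]$, so its error is at most $N^{-12}$. Tests may include an average over which bidders are absent. Averages over $\Omega$ and $\Sigma$ are averages over products of slices, so Lemma 3.3 applies to them too.

**Proof of Proposition 3.4.** Let $(x^*,p^*)$ be the interim form of an optimal mechanism, and let $u^*$ be its utility. Averaging its allocation over the tail types of absent bidders gives a rule whose interim allocation on true core types is $x^*$. We use the following tests:

- each coordinate of this rule, with its owner's core type fixed;
- each payment $p_i^*$;
- the norm $\|v\|_1$ of each bidder's type;
- the welfare $h(v^\circ)$.

Give each point of $\Omega$ the entry that $(x^*,p^*)$ gives its type. By the tests, this plan has deficit at most $N^{-11}$, so (4) holds. Let $p_\tau$, $u_\tau$ and $y_\tau$ be the expectations of $p^*$, $u^*$ and $x^*$ given $\tau$, with $y_\tau$ restricted to $\tau$'s component. Averaging the BIC and IR constraints gives (2). Also
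$$u_\tau-\tau\cdot y_\tau+p_\tau=\mathbb E[(v-\tau)\cdot x^*\mid\tau],$$
so Lemma 2.1(a) gives (3). The program therefore has value at least $\mathsf{OPT}-N^{-2}$.

Now fix its solution, which has $\operatorname{Def}_\Omega(x)\le2N^{-10}$. By (1) and the welfare test, $\langle v\cdot x\rangle_\Omega\le\mu+1$.

A uniform point of a uniform slice is a uniform point of $\Omega$, independent of the slice's index $\rho$. For a fixed point and $k\le k^*$, the left side of the inequality in Definition 3.1 has mean over $\rho$ at most
$$\sum_jc_j^2+\frac1{k^*}\Big(\sum_jc_j\Big)^2\le\frac2k\Big(\sum_jc_j\Big)^2.$$
By Markov's inequality, the point is unclean with probability at most $(2J+1)\delta$.

Each of $\langle p\rangle_\Sigma$ and $\langle(v\cdot x)\mathbf 1_{\rm unclean}\rangle_\Sigma$ has standard deviation at most $nW/\sqrt R\le N^{-4}$. Chebyshev's inequality gives part 1 and the second half of part 3.

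Finally, restrict to $\Sigma$ a rule attaining $\operatorname{Def}_\Omega(x)$. At a fixed point, each coordinate of its interim allocation is now an average over profiles of the other bidders' labels. It is unbiased and has variance at most $n/R$, because two label profiles with no label in common give independent terms. Hence
$$\mathbb E\operatorname{Def}_\Sigma(x)\le2N^{-10}+d\sqrt{n/R}\le3N^{-10}.$$
Markov's inequality gives part 2. Then (1) and the welfare test give the first half of part 3. ∎

## Appendix C. Omitted proofs of Section 4

### C.1 The remaining tests

Fix any possible price list. Put $G(\psi)=\max_x(\psi\cdot x-(1-\varepsilon)\pi(x))$. By linear programming duality, there are bids $\varphi^*\ge0$ on $D$ with
$$V=\langle G(v-\varphi^*)\rangle_D+H_D(\varphi^*).\tag{7}$$
We may take $\varphi^*\le v$. Indeed, replacing it by $\min\{\varphi^*,v\}$ does not increase $H_D$, and leaves $G(v-\varphi^*)$ unchanged because $\pi$ is nondecreasing. Fix one such $\varphi^*$ for each price list.

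For each price list and each choice of labels, we test $\tilde u$, $G(v-\varphi^*)$ and $h(\varphi^*)$. Each has a range of length at most $W$. For each class $c=(w,\ell)$, we also test the indicators of
$$A_c=\{v:F_c(v)>f_c-\zeta\},\qquad Z_c=\Big\{v:\max_{x\in Q_c}\big(w\cdot x+\operatorname{rest}_K(v,x)-C_i(x)\big)\le f_c-\zeta\Big\}.$$
This makes $\exp(N^{O(k^*)})$ tests in all. Assume from now on that all tests and estimates are accurate and that Proposition 3.4 holds.

### C.2 Bounding utilities

**Proof of Proposition 4.1(1) and (2).** Fix a chosen slice. Call a point $\omega'$, with type $v$, *typical* if:

- (i) for every anchor $w$, some entry $(x,p)$ satisfies $w\cdot x+\operatorname{rest}_{K'}(v,x)-p\ge U(w)-\zeta$;
- (ii) some entry satisfies $v\cdot x-p\ge b-\zeta$;
- (iii) $F_c(v)\le f_c$ for every class $c$.

For (i), apply Lemma 3.2 with $l=K'$ to $A=\{g_w>U(w)-\zeta\}$, using the entry $(0,0)$ at unclean points. As $\Pr[A]\ge\theta_{K'}$, condition (i) fails for this anchor on at most a $\theta_{K'}$ fraction of the slice. The same argument with $g_*$ and $l=1$ handles (ii). Condition (iii) fails on at most a $\theta_K$ fraction for each class. Altogether, at most a $2N^{-10}$ fraction of the points are atypical.

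Let $\omega'$ be typical and let $x\in Q_c$, where $c=(w,\ell)$. Let $w'$ be $v$ restricted to its $K'$ largest contributions under $x$. Then
$$\begin{aligned}(1-\delta)v\cdot x&\le w'\cdot x+(1-\delta)\operatorname{rest}_{K'}(v,x)\\&\le U(w')-\ell+w\cdot x+(1-\delta)\operatorname{rest}_{K'}(v,x)\\&\le U(w')+\big(C_i(x)+f_c-\ell\big).\end{aligned}$$
Every allocation $x'$ satisfies $v\cdot x'\ge w'\cdot x'+\operatorname{rest}_{K'}(v,x')$. So (i) and (2) give $U(w')\le u(\omega')+\zeta$. The other options give utility at most $u(\omega')+\zeta$ by (2) and (ii). These bounds survive mixing and disposal, so $\tilde u\le u(\omega')+\zeta$.

The range of $\tilde u$ has length at most $W$, so $\tilde u\le2W+\zeta$ at atypical points. Averaging and applying the test for $\tilde u$ proves part 1.

For part 2, a core type has expected $\ell_1$ norm $O(d\ln T)$. By the norm test and Markov's inequality, some typical point has $\|v\|_1\le N^2-\zeta$. At this point, (i), (ii) and (2) give $U(\tau)\le u_\tau+N^2$ and $b\le N^2$.

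For $x\in Q_c$, condition (iii) implies $w\cdot x-C_i(x)\le f_c$. Together with the constraint for anchor $\tau$, this gives
$$\tau\cdot x-\big(C_i(x)+f_c-\ell\big)\le U(\tau).$$
Rounded tail entries give utility at most $u_\tau+\zeta$, and $u_\tau\ge0$. This proves part 2. ∎

### C.3 Delivering the planned revenue

**Claim C.1.** *At every kept point, $\hat x(\omega)$ maximizes $v(\omega)\cdot x-C_i(x)$ over $Q_{c(\omega)}$ up to $3\zeta$.*

*Proof.* Write $\hat x$ and $\varphi$ for their values at this point. The saddle point property says that $\hat x$ maximizes $(v-\varphi)\cdot x$ over $Q_c$.

The point has weight at least $1/(2Rm^B)$, and its bid enters $H_\Sigma$ as this weight times $S_i(\varphi)$. By the accuracy of our estimate of $H_\Sigma$, the bid $\varphi$ maximizes $\psi\cdot\hat x-S_i(\psi)$ up to $\zeta$. Hence
$$C_i(\hat x)\le\varphi\cdot\hat x-\widehat S_i(\varphi)+\widehat S_i(0)+3\zeta.$$
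Also $C_i(x)\ge\varphi\cdot x-\widehat S_i(\varphi)+\widehat S_i(0)$ for every $x$. Combining these three facts proves the claim. ∎

**Claim C.2.** *Outside a $2N^{-10}$ fraction of each chosen slice, every kept point of class $(w,\ell)$ satisfies $v\cdot\hat x-\pi(\hat x)\ge\ell-4\zeta$.*

*Proof.* The set $A_c$ has measure at least $\theta_K$ on the slice. By the tests, it has measure at least $\theta_K/2$ under the true core distribution.

Apply Lemma 3.2 to that distribution, with singleton buckets and $l=K$. For each $v\in A_c$, use an allocation attaining $F_c(v)$. The definitions of $A_c$ and $Z_c$ give the lemma's hypothesis. So $Z_c$ has true measure at most $\theta_K$, and measure at most $2\theta_K$ on the slice. Exclude the union of these sets over all classes.

At any remaining kept point, $w$ is a restriction of $v$ to at most $K$ components. Hence $v\cdot x\ge w\cdot x+\operatorname{rest}_K(v,x)$, and so $\max_{Q_c}(v\cdot x-C_i(x))>f_c-\zeta$. Now apply Claim C.1 and $\pi(\hat x)\le C_i(\hat x)+f_c-\ell$. ∎

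**Proof of Proposition 4.1(3).** All averages here are over $\Sigma$. Let $\bar x$ be $\hat x$ with the points excluded in Claim C.2 set to zero. Applying the tests to (7), and then using (1) with $\varphi^*\le T$, gives
$$V\ge\langle v\cdot\bar x-(1-\varepsilon)\pi(\bar x)\rangle-T\operatorname{Def}(\hat x)-O(N^{-2}).$$
Write $v\cdot\bar x-(1-\varepsilon)\pi(\bar x)=\varepsilon\,v\cdot\bar x+(1-\varepsilon)(v\cdot\bar x-\pi(\bar x))$. By Claim C.2, $\pi(0)\le0$ and $T\le\varepsilon W$,
$$V\ge\varepsilon\big(\langle v\cdot\hat x\rangle-W\operatorname{Def}(\hat x)\big)+(1-\varepsilon)\langle\ell\,\mathbf 1_{\rm kept}\rangle-O(N^{-2}).$$

The expression in parentheses is the payoff that $\hat x$ guarantees in the game of Step 2. The plan $x\mathbf 1_{\rm kept}$ is allowed in that game and has deficit at most $N^{-8}$. Since $\hat x$ is optimal up to $\zeta$,
$$V\ge\big\langle(\varepsilon\,v\cdot x+(1-\varepsilon)\ell)\mathbf 1_{\rm kept}\big\rangle-O(N^{-2}).$$

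At a kept point, $v\cdot x=u+p$ and
$$0\le u-\ell\le\operatorname{rest}_K-\operatorname{rest}_{K''}+\delta\,v\cdot x+\zeta.$$
At any other point, $u+\varepsilon p\le v\cdot x$. Clean points that are not kept form at most an $N^{-20}$ fraction of each slice. Proposition 3.4(3), Lemma 2.1(b) and (5) therefore give
$$V\ge\langle u+\varepsilon p\rangle-\varepsilon^2\langle\operatorname{rest}_\kappa\mathbf 1_{\rm clean}\rangle-O(\varepsilon^2)\mathsf{OPT}.$$

Finally, by the definition of $b$, clean points satisfy $(1-\delta)\operatorname{rest}_\kappa\le p+b$ outside a $\theta_1$ fraction of each slice. So $\langle\operatorname{rest}_\kappa\mathbf 1_{\rm clean}\rangle\le2\langle p+b\rangle+O(N^{-2})$. ∎

## Appendix D. Omitted proofs of Section 5

**Proof of Proposition 5.1.** *Incentives.* Fix bidder $i$'s report and replica index $k$, and suppose the others are truthful. Their reports are distributed like simulated replicas. So the table of types and labels is independent of which of the $M$ rows through $(i,k)$ is real. Conditioned on the table, her expected allocation is exactly $x_{ik}$. The distribution of the rest of the table does not depend on her report.

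Her conditional utility is the value of (6) at the chosen solution, evaluated with her true type, minus a term that does not depend on her report. Truthful reporting maximizes this. The subtracted term is the optimum of (6) subject to $x_{ik}=0$, so truthful utility is nonnegative.

*Revenue.* Externalities are nonnegative and $\pi$ is nondecreasing, so payments are nonnegative. Under truthful reports the real row is independent of the table. Revenue is therefore $1/M$ times the expected total charge to all replicas. Since $-\pi(0)\ge b\ge0$, it is at least $(1-\varepsilon)(\Pi+\langle b\rangle_\Sigma)$.

*The objective.* Take a rule $y$ and a plan $x$ attaining $V$. The *target* of a core replica is its allocation under $x$. The target of a tail replica is its rounded $y_\tau$.

In rows without a tail replica, use $y$. In every other row, serve only the replica that owns the leading component, and give it its target. Let $x_{ik}$ be the coordinatewise minimum of $z_{ik}$ and the target. Since $\pi$ is nondecreasing, the objective is at least its value at the targets minus the value of the shortfalls. The expected value at the targets, divided by $M$, is at least
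$$V+\sum_\tau q_\tau\big(\tau\cdot y_\tau-\zeta-(1-\varepsilon)p_\tau\big).$$

The $M$ rows through a replica contain independent profiles of opponents. If $y$ were used in every row, with tail replicas treated as absent, a core replica's expected shortfall would be at most $1/\sqrt M$ per element. This costs at most $dT/\sqrt M\le N^{-2}$ in total. Every further shortfall concerns a non-leading component in a row containing a tail replica. By Lemma 2.1(a), these cost at most $N^{-3}$. ∎
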